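\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Bubbling of $G_2$- and $\Spin(7)$-instantons and Fueter sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sequence of $G_2$- or $\Spin(7)$-instantons can lose energy and topology along a calibrated submanifold of codimension four. Donaldson and Segal predicted that this requires the submanifold to carry a Fueter section of a bundle of instanton moduli spaces. We prove the prediction when the bubbling locus and the limit connection are smooth, for every rank and every multiplicity, with no assumption on the sizes of the bubbles. The section takes values in the Uhlenbeck completion of the framed moduli space. It is nontrivial, H\"older continuous, and smooth on a dense open set. For $\mathrm{SU}(2)$, multiplicity one and a torsion-free limit structure, it comes from a smooth harmonic spinor, so that bubbling is obstructed by a linear Dirac operator.
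\end{abstract}

\textbf{Keywords:} Instantons, Bubbling, Fueter sections, Cayley submanifolds, Associative submanifolds, Harmonic spinors, Yang--Mills.

\textbf{MSC codes:} 53C07, 58E15, 53C38, 53C26.

\tableofcontents

\section{Introduction and main results}
The following conventions are in force in the whole article.
\begin{itemize}
\item $X$ is an $8$-manifold, not necessarily compact, and $\Phi_j,\Phi$ are $\Spin(7)$-structures on $X$ with $\Phi_j\to\Phi$ in $C^\infty_{\rm loc}$. Torsion is allowed unless we say otherwise.
\item $P\subset X$ is a closed, connected, embedded $\Phi$-Cayley submanifold with normal bundle $N$.
\item Bundles are Hermitian of rank $r\geq2$, connections are unitary, and $|\xi|^2=-\operatorname{tr}\xi^2$ on $\mathfrak u(r)$.
\end{itemize}
By the \emph{$G_2$ case} we mean that $X=S^1\times Y$, that $P=S^1\times Q$ with $Q\subset Y$ associative, and that all data come from $G_2$-structures and $G_2$-instantons on $Y$. In that case every construction below is performed $S^1$-invariantly, and the objects we obtain live on $Q$.

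\subsection{Sequences of instantons with bounded energy}
A connection $A$ is a \emph{$\Phi$-instanton} if $*(F_A\wedge\Phi)=-F_A$. Dimensions seven and eight are supercritical for the Yang--Mills energy, and a sequence of bounded energy may converge to a connection on a different bundle. Sil \cite{Sil} studies when the topology survives such a limit. He proves, for a range of exponents, that it stabilizes along a subsequence if the curvatures do not concentrate in a scale-invariant Morrey norm.

For instantons, concentration is described by the work of Uhlenbeck \cite{Uh}, Nakajima \cite{Na} and Tian \cite{Tian}. Energy and second Chern class are lost along a calibrated rectifiable set of codimension four. Removable singularities were studied by Tao--Tian \cite{TT}, and the energy identity is due to Naber--Valtorta \cite{NV}. We consider the case in which both parts of the limit are smooth.

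\begin{definition}\label{def:bubbling}
Let $A_j$ be smooth $\Phi_j$-instantons on $X$, let $B$ be a smooth $\Phi$-instanton on a bundle $E\to X$, and let $k\geq1$ be an integer. We say that $A_j$ \emph{bubbles along $P$ with limit $B$ and multiplicity $k$} if $A_j\to B$ in $C^\infty_{\rm loc}(X\setminus P)$ up to bundle isomorphisms and
\[
|F_{A_j}|^2\,\mathrm{vol}\rightharpoonup|F_B|^2\,\mathrm{vol}+8\pi^2k\,\mathcal H^4\llcorner P .
\]
\end{definition}

The results just quoted impose no relation between $B$ and $P$.

\begin{question*}
Which triples $(B,P,k)$ occur in this way?
\end{question*}

\subsection{The prediction of Donaldson and Segal}
Donaldson and Segal \cite{DS} proposed an answer; see also Haydys \cite{Ha}. On each normal space $N_x$ the connection $A_j$ should resemble a small anti-self-dual (ASD) connection, framed at infinity by $E_x$. After rescaling, these should form a section of a bundle of instanton moduli spaces over $P$. The section should solve a nonlinear Dirac equation coupled to $B$, called the \emph{Fueter equation}. In the $G_2$ case such sections are expected to exist only in codimension one. This picture underlies the proposals for counting $G_2$-instantons in \cite{DS,DW}.

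The converse direction has been studied by gluing. Walpuski \cite{W1,W2} constructed bubbling families from smooth Fueter sections under transversality assumptions; see also Brendle \cite{Br}. Lotay--Oliveira \cite{LO} verified the picture for a symmetric family. Adiabatic limits in which the \emph{metric} is collapsed at a prescribed rate were analysed by Dostoglou--Salamon \cite{DoS} and Chen \cite{Ch}. To our knowledge, the necessity of a Fueter section for an arbitrary bubbling sequence has remained open, even for $\mathrm{SU}(2)$ and $k=1$.

The difficulty is that Definition \ref{def:bubbling} provides no scale. The bubbles over different points of $P$ might have incomparable sizes, or oscillate rapidly along $P$. They might also lie at a distance from $P$ much larger than their size.

\subsection{Main results}
A \emph{framed ideal instanton of charge $k$} is a framed ASD connection on $\R^4$ of charge $l\le k$, together with $k-l$ unordered points of $\R^4$. Let $\mathfrak M_k\to P$ be the bundle whose fibre at $x$ consists of the ideal instantons of charge $k$ on $N_x$ framed by $E_x$. The fibres are stratified by hyperk\"ahler manifolds. A \emph{Fueter section} is a bounded $W^{1,2}$ section which solves the Fueter equation almost everywhere. Precise definitions are in Section \ref{sec:prelim}.

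\begin{theorem}\label{thm:main}
Suppose $A_j$ bubbles along $P$ with limit $B$ and multiplicity $k$. Then $\mathfrak M_k$ has a Fueter section $u$ with the following properties.
\begin{enumerate}[(i)]
\item $u$ is nontrivial: for some $x\in P$, $u(x)$ is not the flat connection together with one point of multiplicity $k$.
\item Along a subsequence there are numbers $h_j\to0$, and embeddings $\Theta_j$ of a disc bundle in $N$ converging smoothly to the normal exponential map, such that for a.e. $x\in P$ the pullbacks of $A_j$ under $y\mapsto\Theta_j(x,h_jy)$ converge to $u(x)$. That is, the connections converge in $L^2_{\rm loc}(N_x)$ in suitable gauges and the energy densities converge as measures.
\item $u$ is H\"older continuous. Outside a closed nowhere dense subset of $P$, it is locally a smooth section of a single stratum.
\end{enumerate}
\end{theorem}

Thus one scale $h_j$ works over all of $P$. Property (i) says that $u$ is not merely an infinitesimal deformation of $P$. In the basic case, the conclusion becomes linear and the singular set disappears.

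\begin{theorem}\label{thm:spinor}
Suppose in addition that $\Phi$ is torsion-free, the structure group is $\mathrm{SU}(2)$ and $k=1$. Then $P$ has a spin structure for which the twisted Dirac operator
\[
D_B:\Gamma(S^+\otimes E|_P)\to\Gamma(S^-\otimes E|_P)
\]
has nonzero kernel. In the $G_2$ case, $Q$ has a spin structure for which the Dirac operator twisted by $B|_Q$ has nonzero kernel.
\end{theorem}

The spinor here is smooth and single-valued. Branched $\mathbb Z/2$ harmonic spinors, which occur in the compactness theorems of \cite{Ta,HW}, do not arise in this situation.

For higher rank and multiplicity we obtain a vanishing theorem. When $\Phi$ is torsion-free, let $\mathcal R_N$ and $\mathcal R_B$ be the curvature terms in the Weitzenb\"ock formulas $D^*D=\nabla^*\nabla+\mathcal R$ for McLean's deformation operator on $N$ and for $D_B$. Both are defined locally, without a spin structure.

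\begin{theorem}\label{thm:vanishing}
Let $\Phi$ be torsion-free. If $\mathcal R_N$ and $\mathcal R_B$ are positive definite on $P$, then no sequence of instantons bubbles along $P$ with limit $B$, whatever the multiplicity.
\end{theorem}

We do not treat singular bubbling loci, or limit connections which are singular on $P$. We also do not estimate the dimension of the exceptional set in Theorem \ref{thm:main}(iii).

\subsection{The neck estimate and the choice of scale}
Everything rests on the estimate
\[
|F_{A_j}|\le C\bigl(1+h^2\rho^{-4}\bigr).
\]
Here $\rho$ is the distance from an approximately Cayley submanifold and $h$ is the radius of a tube containing the bubbles. This is a higher-dimensional counterpart of R\aa de's decay estimate \cite{Ra}. Because its exponents are sharp, the connection can be cut at $\rho=\sqrt h$ at an energy cost $O(h^2)$, which is the order of the Dirichlet energy of the section we seek.

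We choose the submanifold in a Kuranishi family so that $h$ is almost minimal. A mean value inequality, modelled on Allard's height bound \cite{All}, then shows that the limit is nontrivial. The idea of centering before blowing up is Almgren's \cite{Alm}. Finally, continuity of the limit comes from a regularity theorem for Sobolev maps into the singular ADHM quotient.

\subsection{Organization of the article}
Section \ref{sec:prelim} fixes notation and recalls the facts we use. Section \ref{sec:prep} contains the gauge-theoretic estimates. Section \ref{sec:reg} concerns the regularity of Fueter sections and is independent of Section \ref{sec:prep}. The three theorems are proved in Section \ref{sec:proofs}.

\section{Notations and preliminaries}\label{sec:prelim}
We write $a\lesssim b$ for $a\le Cb$, where $C$ is independent of $j$ and of the small scales involved. Vectors and covectors are identified by the metric.

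\subsection{Instantons}
The instanton equation reads $\pi_7F=0$, where $\pi_7=\frac14(1+*(\Phi\wedge\cdot))$ is an orthogonal projection on $2$-forms. The form $\omega=-\langle F\wedge F\rangle$ is closed. For a $4$-form $\Xi$ define $[\Xi]$ by $\Xi\wedge\omega=[\Xi]\,\mathrm{vol}$, and put
\[
T(v,v')=|F|^2\ip v{v'}-2\ip{i_vF}{i_{v'}F}.
\]
Then $\operatorname{tr}T=4|F|^2$ and $T(v,v)\le|F|^2|v|^2$. Expanding $i_v(v'\wedge\Phi\wedge\omega)=0$ gives
\begin{equation}\label{eq:stress}
[v'\wedge i_v\Phi]=T(v,v').
\end{equation}
For a compactly supported vector field $V$ we have $\int d(i_V\Phi)\wedge\omega=0$, and hence
\begin{equation}\label{eq:stat}
\Bigl|\int\ip T{\nabla V}\Bigr|\lesssim\int|V||F|^2 .
\end{equation}
We use the following standard facts; see \cite{Na,Tian}, and \cite{CW} for non-closed $\Phi$. They hold uniformly for our sequence, on small balls near $P$.

\begin{proposition}\label{prop:std}
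\begin{enumerate}[(i)]
\item $\int_{B_s}|F|^2\lesssim s^4$.
\item If $\delta^2=s^{-4}\int_{B_s}|F|^2$ is small enough, then $s^2\sup_{B_{s/2}}|F|\lesssim\delta$.
\item If $s^2\sup_{B_s}|F|\lesssim1$, then $s\sup_{B_{s/2}}|\nabla_AF|\lesssim\sup_{B_s}|F|$.
\item On $\{|x|\le s,\ s\le|y|\le2s\}\subset\R^4\times\R^4$, any connection for which $s^2\sup|F|$ is small has a gauge with $|A|\lesssim s\sup|F|$.
\end{enumerate}
\end{proposition}

For (iv), cover the domain by two contractible pieces with connected overlap and take radial gauges on them. The transition function is nearly constant and can be cut off.

\subsection{Cayley planes and submanifolds}\label{sec:cayley}
Let $V$ be a Cayley plane with orthogonal complement $N$. In an adapted orthonormal coframe $(e^i,dy^a)$ the Cayley form is
\begin{equation}\label{eq:model}
\Phi^0=e^{1234}+dy^{1234}+\textstyle\sum_{a=1}^3\alpha_a\wedge\beta_a,\qquad\alpha_a\in\Lambda^+V,\quad\beta_a\in\Lambda^+N .
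\end{equation}
The equation $\pi_7F=0$ has two parts. One identifies the self-dual part of $F|_N$ with that of $F|_V$. The other is
\begin{equation}\label{eq:mixed}
\textstyle\sum_{i=1}^4I_i\,(i_{e_i}F)|_N=0 .
\end{equation}
Here $I_1=1$, and $I_2,I_3,I_4$ are anticommuting complex structures on $N$ given by self-dual forms. Write $\gamma(\sum e^i\otimes a_i)=\sum I_ia_i$. Invariantly, $\gamma$ is a Clifford multiplication from $V^*\otimes N$ onto a $4$-dimensional space $N'$. Its kernel is the tangent space at $V$ to the Grassmannian of Cayley planes. If $F$ is ASD on $N$, then
\begin{equation}\label{eq:commute}
I_i(i_vF)=i_{I_iv}F\qquad(v\in N).
\end{equation}

The graph of a small section $v$ of $N\to P$ is $\Phi_j$-Cayley exactly when a first order expression $\mathcal C_j(v)\in\Gamma(N')$ vanishes. For $\Phi$, the linearization $L$ at $v=0$ is elliptic with symbol $\gamma$. We fix a conformal connection $\nabla^N$ on $N$ such that
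\[
L=\gamma\circ\nabla^N .
\]
If $\Phi$ is torsion-free we take the normal Levi-Civita connection, by McLean \cite{Mc}. In general such a connection exists, because $\gamma$ induces an isomorphism $V^*\otimes(\R\oplus\Lambda^-N)\to\operatorname{Hom}(N,N')$; this is the isomorphism $\mathbb H\otimes_\R\mathbb H\cong\operatorname{End}_\R\mathbb H$. The horizontal planes of $\nabla^N$ are $\Phi$-Cayley up to an error $O(|y|^2)$.

\subsection{Ideal instantons and the ADHM quotient}\label{sec:adhm}
Let $\M_l$ be the moduli space of ASD connections on $\R^4$ of rank $r$ and energy $8\pi^2l$, framed at infinity. Its tangent space at $A$ is
\[
H_A=\{b\in L^2:\ d_A^*b=0,\ d_A^+b=0\}\subset L^2\cap L^\infty .
\]
The $L^2$ metric and the pointwise action of the $I_i$ make $\M_l$ hyperk\"ahler. Put
\[
\Mb=\bigsqcup_{l\le k}\M_l\times\operatorname{Sym}^{k-l}\R^4 ,
\]
with the Uhlenbeck topology. A \emph{stratum} is obtained by fixing $l$ and the multiplicities $m_\nu$ of the distinct points $y_\nu$. The \emph{energy measure} of an element is $|F_A|^2dy+8\pi^2\sum m_\nu\delta_{y_\nu}$.

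Let $\Gamma=\mathrm U(k)$ act on the quaternionic vector space
\[
W=(\R^4\otimes\mathfrak u(k))\oplus\operatorname{Hom}_{\mathbb C}(\mathbb C^k,S^+\otimes\mathbb C^r).
\]
Let $\mu^{-1}(0)$ be the set of $\Psi$ with $\ip{J\xi\Psi}\Psi=0$ for all $\xi\in\mathfrak u(k)$ and $J\in\{I_2,I_3,I_4\}$. We use the ADHM theorem in the following form; see \cite[Sections 3.3--3.4]{DK} and \cite[Chapter 3]{Na2}, \cite{Ma} for the metric, and \cite{DaS} for the strata.

\begin{proposition}\label{prop:adhm}
There is a homeomorphism $\Mb\cong\mu^{-1}(0)/\Gamma$, equivariant for orientation-preserving similarities of $\R^4$ and changes of framing. The strata correspond to orbit types. On each stratum, the quotient hyperk\"ahler structure agrees, up to normalization, with the product of the $L^2$ structure and the flat structures on the points weighted by their multiplicities.
\end{proposition}

We give $\Mb$ the distance $d_0([\Psi],[\Psi'])=\min_{g\in\Gamma}|\Psi-g\Psi'|$. A tangent vector to the stratum at $[\Psi]$ is represented by a \emph{horizontal} vector of $W$. Such a vector is orthogonal to all $\xi\Psi$ and $J\xi\Psi$. The centre of mass $c:\Mb\to\R^4$ of the energy measure is the trace part of the first summand of $W$. It is Lipschitz and equivariant, and its differential commutes with the $I_i$.

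\subsection{Fueter sections}
A map $u$ from a domain in $\R^4$ to $\Mb$ is of class $W^{1,2}$ if it is absolutely continuous on almost every coordinate line, with speed in $L^2$. Equivalently, the functions $d_0(u,q)$, $q\in\Mb$, are in $W^{1,2}$ with a common $L^2$ majorant for their gradients.

Such a map is Lipschitz on sets of almost full measure. Hence almost every $x$ is a density point of the preimage of the stratum containing $u(x)$, and $u$ has an approximate derivative at $x$ tangent to that stratum. We write $\Psi(x)$ for a representative of $u(x)$, and $\Psi_i(x)$ for the horizontal representative of $\partial_iu(x)$. For a $\Gamma$-invariant $C^1$ function $G$ on $W$ we have $\partial_iG(u)=dG_\Psi(\Psi_i)$.

The bundle $\mathfrak M_k$ is associated with the frame bundles of $N$ and $E|_P$. So $\nabla^N$ and $B|_P$ define a covariant derivative $\nabla$ on it.

\begin{definition}
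A \emph{Fueter section} of $\mathfrak M_k$ is a bounded $W^{1,2}$ section with $\gamma(\nabla u)=\sum_iI_i\nabla_{e_i}u=0$ almost everywhere.
\end{definition}

\section{Preparatory results}\label{sec:prep}
In this section $A_j$ is as in Definition \ref{def:bubbling}, and $j$ is large.

\subsection{Approximately Cayley submanifolds and the height}\label{sec:height}
There may be no $\Phi_j$-Cayley submanifold near $P$, so we use a Kuranishi family. Let $\mathcal O=\ker L^*$. By the implicit function theorem, for $\xi$ in a small closed ball $\mathfrak B\subset\ker L$ there is a unique small section $v_j(\xi)$ whose projection to $\ker L$ is $\xi$ and for which
\[
o_j(\xi):=\mathcal C_j(v_j(\xi))\in\mathcal O .
\]
The maps $v_j,o_j$ converge smoothly to maps $v,o$ with $v(\xi)=\xi+O(|\xi|^2)$ and $o(\xi)=O(|\xi|^2)$.

At each point of the graph of $v_j(\xi)$, take the $\Phi_j$-Cayley plane nearest to the tangent plane. Identify its orthogonal complement isometrically with $N_x$, and apply the exponential map. This gives embeddings $\Theta_{j,\xi}$ of a fixed disc bundle of $N$. They depend smoothly on $\xi$, and converge to the normal exponential map as $j\to\infty$ and $\xi\to0$.

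We pull everything back by $\Theta_{j,\xi}$. Let $\pi:N\to P$ be the projection, let $y$ be orthonormal fibre coordinates, and put $\rho=|y|$. Locally there is a frame $e_i$ of $P$, bounded with its derivatives, such that
\begin{equation}\label{eq:close}
\Phi_j=\Phi^0+O(\rho+|o_j(\xi)|),
\end{equation}
with $\Phi^0$ as in \eqref{eq:model}. Fix small constants $\varepsilon,\rho_0>0$, as required in the next proof, with $\rho_0^2|F_B|<\varepsilon/2$ near $P$. Then shrink $\mathfrak B$ so that all the graphs lie within $\rho_0/4$ of $P$.

\begin{definition}
The \emph{height} $h_j(\xi)$ is the infimum of all $h>|o_j(\xi)|$ such that $\rho^2|F_{A_j}|\le\varepsilon$ on $\{h\le\rho\le\rho_0\}$.
\end{definition}

In the next three subsections we fix $j$, $\xi$ and a small positive $h\geq h_j(\xi)$. We write $A=A_j$ and $\sigma=\sqrt h$. We let $\chi$ be a cutoff function of $\rho/\sigma$, equal to $1$ for $\rho\le\sigma$ and to $0$ for $\rho\geq2\sigma$.

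\subsection{The neck estimate}
\begin{lemma}\label{lem:neck}
On $\{h\le\rho\le\rho_0\}$ we have $|F|\lesssim1+h^2\rho^{-4}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Some decay.} We first show that, for some $\alpha>0$,
\begin{equation}\label{eq:alpha}
\rho^2|F|\lesssim\rho^2+(h/\rho)^\alpha .
\end{equation}
We have $d_AF=0$ and $d_A^*F=\pm*(F\wedge d\Phi_j)$. The symbol of $d+d^*$ is injective, which gives the refined Kato inequality
\[
|\nabla_AF|^2-|\nabla|F||^2\geq c|\nabla_AF|^2-C|F|^2 .
\]
Combine it with the Weitzenb\"ock formula. For some fixed $\beta\in(\frac12,1)$, the function $v=|F|^\beta$ satisfies
\[
\Delta v\geq-C(1+|F|)v\qquad\text{where }v>0,
\]
with $\Delta=\operatorname{div}\nabla$. Fix $0<\eta<\min(\beta,2-2\beta)$ and put
\[
b_1=\rho^{-\eta},\qquad b_2=h^{-2\beta}(h/\rho)^{2-\eta}.
\]
Then $\Delta b_i\le-c\rho^{-2}b_i$ on the neck. As $1+|F|\le(\rho_0^2+\varepsilon)\rho^{-2}$, both functions are strict supersolutions when $\varepsilon,\rho_0$ are small. Moreover $v\le b_2$ on $\{\rho=h\}$, and $v\lesssim1$ on $\{\rho=\rho_0\}$ because $A_j\to B$ there. The maximum principle for $v/(b_1+b_2)$ gives $v\lesssim b_1+b_2$.

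For $\rho\le\sigma$ we have $b_1\le b_2$. For $\rho\geq\sigma$ the bound just obtained gives $\rho^2(1+|F|)\lesssim\rho^{2\nu}$ for some $\nu>0$. So $2-\rho^\nu$ is also a strict supersolution on $\{\sigma\le\rho\le\rho_1\}$, for a fixed small $\rho_1$. A second application of the maximum principle gives $v\lesssim1+b_2$ on the whole neck. This is \eqref{eq:alpha} with $\alpha=(2-\eta)/\beta-2$.

\smallskip\noindent\textbf{Step 2: Doubling the exponent.} Suppose \eqref{eq:alpha} holds with $\alpha\in(0,2)$, $\alpha\neq1$. We show that it holds with $\alpha'=\min(2\alpha,2)$. After decreasing the initial $\alpha$ slightly, finitely many such steps prove the lemma.

Define $R$ by $R^2=(h/R)^\alpha$. It suffices to consider a point $z$ with $s:=\rho(z)\in[10h,R/10]$. Take coordinates $z'=(x,y)$ centred at $\pi(z)$, with $e_i=\partial_i$ at the origin. Below, $\pi_7$ and $d^*$ refer to the constant structure $\Phi^0$ at the origin.

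On $\{|x|\le R,\ \rho=R\}$ take a gauge with $|A|\lesssim R$, and extend it inwards by parallel transport along $\partial_\rho$. On $\Omega=\{|x|\le R,\ h\le\rho\le R\}$ this gives
\begin{equation}\label{eq:radial}
\rho|A|\lesssim R^2+\int_\rho^R\lambda|F|\,d\lambda\lesssim(h/\rho)^\alpha,\qquad\rho^2|F|\lesssim(h/\rho)^\alpha,\qquad|\pi_7F|\lesssim|z'||F| .
\end{equation}

Let $\psi$ be a radial bump function of mass one on $B_{s/4}(z)$, and let $\psi_0$ be its Newtonian potential, so that $d^*d\psi_0=\psi$. For a constant unit $\mathfrak u(r)$-valued $2$-form $\vartheta$ put
\[
U=\psi\vartheta-4\pi_7dd^*(\psi_0\vartheta).
\]
Since $4d^*\pi_7d=d^*d$ on $1$-forms, we have $d^*U=0$. Also $|U|\lesssim(s+|z'|)^{-8}$. Let $\zeta$ be a cutoff function which rises from $0$ to $1$ on $\{h\le\rho\le2h\}$ and falls to $0$ on $\{R/2\le|z'|\le R\}$. From $\int\ip{d(\zeta A)}U=0$ and $dA=F-A\wedge A$ we get
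\[
\Bigl|\int\psi\ip F\vartheta\Bigr|\lesssim\int_\Omega\frac{|d\zeta||A|+|A|^2+|z'||F|}{(s+|z'|)^8}\,dz' .
\]
By \eqref{eq:radial}, the inner cutoff contributes $O(h^2s^{-4})$. The outer cutoff contributes $O(R^{-2}(h/R)^\alpha)=O(1)$. After integration in $x$, the two remaining terms are bounded by
\[
\int_h^R\frac{\rho\,(h/\rho)^{2\alpha}}{(s+\rho)^4}\,d\rho\lesssim s^{-2}(h/s)^{\alpha'},\qquad
\int_h^R\frac{\rho\,(h/\rho)^{\alpha}}{(s+\rho)^3}\,d\rho\lesssim s^{-1}(h/s)^\alpha\le1+s^{-2}(h/s)^{2\alpha}.
\]
Finally, the mean value formula for $(d+d^*)^2$ and Proposition \ref{prop:std}(iii) give
\[
\Bigl|F(z)-\int\psi F\Bigr|\lesssim s\sup_{B_{s/4}(z)}|(d+d^*)F|\lesssim s^{-2}(h/s)^{2\alpha}+s^{-1}(h/s)^\alpha .
\]
Together these bounds prove \eqref{eq:alpha} with $\alpha'$.
\end{proof}

\subsection{Tilt and height estimates}
Put $t^2=\sum_i|i_{e_i}F|^2$ and $w=(\rho+h)|F|$. Let $F^+$ denote the self-dual part of the restriction of $F$ to a fibre. By \eqref{eq:close}, $F=F^0+O(w)$, where $F^0$ solves the algebraic instanton equation for $\Phi^0$. Hence
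\begin{equation}\label{eq:plus}
|F^+|\lesssim t+w .
\end{equation}

\begin{lemma}\label{lem:tilt}
\begin{enumerate}[(i)]
\item $\int_{\{\rho\le2\sigma\}}(t^2+w^2)\lesssim h^2$.
\item If $B_s(z)\subset\{\rho\le\sigma\}$ and $2s\le\ell$, with $\ell$ small, then
\[
s^{-4}\int_{B_s(z)}\rho^2|F|^2\lesssim\ell^{-4}\int_{\{\rho\le2\sigma\}}\rho^2|F|^2+\ell h^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma=\{\sigma\le\rho\le2\sigma\}$. By Lemma \ref{lem:neck}, $|F|\lesssim1$ on $\Sigma$. Use Proposition \ref{prop:std}(i) where $\rho\le h$, and Lemma \ref{lem:neck} elsewhere. For every small ball this gives
\begin{equation}\label{eq:morrey}
\int_{B_\lambda\cap\{\rho\le2\sigma\}}w^2+|B_\lambda\cap\Sigma|\lesssim h^2\lambda^4 .
\end{equation}

Let $Y=y\cdot\partial_y$ and $\Xi=i_Y\Phi^0$, so that $d\Xi=\mathcal L_Y\Phi^0-i_Yd\Phi^0$. The last form has size $O(\rho)$ and contains one factor $dy$, so it contributes $O(wt)$ to $[d\Xi]$. By \eqref{eq:model}, the quadratic form $F\mapsto[\mathcal L_Y\Phi^0]$ does not involve the ASD part of $F|_N$. All other components of $F$ are $O(t+w)$. By \eqref{eq:stress}, the value of this quadratic form at $F^0$ is
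\[
4|F^0|^2-2\textstyle\sum_a|i_{\partial_{y^a}}F^0|^2=2\sum_i|i_{e_i}F^0|^2 .
\]
Thus $[d\Xi]=2t^2+O(wt+w^2)$. Also $[d\varphi\wedge\Xi]=T(Y,\nabla\varphi)+O(|\nabla\varphi|w^2)$ by \eqref{eq:stress}. For $\varphi\geq0$ supported over a chart, the identity $\int d(\chi\varphi\Xi)\wedge\omega=0$ therefore gives
\begin{equation}\label{eq:cacc}
\int\chi\bigl(\varphi t^2+T(Y,\nabla\varphi)\bigr)\lesssim\int\chi(\varphi+|\nabla\varphi|)w^2+\int_\Sigma\varphi .
\end{equation}
If $\varphi$ depends only on $x$, then $|T(Y,\nabla\varphi)|\lesssim|\nabla\varphi|w(t+w)$. Taking for $\varphi$ the square of a cutoff function and using \eqref{eq:morrey}, we obtain (i).

For (ii), let $\delta$ be the distance from $z$. Put $\varphi=\zeta\,(s^2+\delta^2)^{-1}$, where $\zeta$ cuts off between $\delta=\ell/2$ and $\delta=\ell$. Apply \eqref{eq:stat} to $V=\chi\rho^2\nabla\varphi$, and note that $\nabla\rho^2=2Y+O(\rho(\rho+h))$. By \eqref{eq:cacc} and \eqref{eq:morrey},
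\[
-\int\chi\rho^2\ip T{\nabla^2\varphi}\lesssim\int_{B_\ell(z)}\frac{\chi w^2+1_\Sigma}{(s+\delta)^3}\lesssim\ell h^2 .
\]
Since $\operatorname{tr}T=4|F|^2$ and $T\le|F|^2$, on $B_{\ell/2}(z)$ we have
\[
-\ip T{\nabla^2\varphi}\geq\frac{8s^2}{(s^2+\delta^2)^3}|F|^2-C\varphi|F|^2 .
\]
Elsewhere $|\nabla^2\varphi|\lesssim\ell^{-4}$. The term containing $\varphi|F|^2$ is again controlled by \eqref{eq:morrey}, and (ii) follows.
\end{proof}

\subsection{Cutting the neck}
\begin{lemma}\label{lem:cut}
There are a Hermitian bundle $E'\to P$, a connection $B'$ on it with $|F_{B'}|\lesssim1$, and a unitary identification over $\Sigma$ of the bundle of $A$ with $\pi^*E'$, such that $|A-\pi^*B'|\lesssim\sigma$ on $\Sigma$.
\end{lemma}

\begin{proof}
Cover $P$ by balls $O_\nu$ of radius comparable to $\sigma$, with bounded overlap, and take a subordinate partition of unity $\zeta_\nu$. Over each $O_\nu$, Proposition \ref{prop:std}(iv) gives a gauge on $\Sigma$ with $|A|\lesssim\sigma$. The transition functions have derivatives $O(\sigma)$. In variables rescaled by $\sigma$, they are therefore within $O(\sigma^2)$ of constants in $C^1$.

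For $x\in O_\nu$, consider the $L^2$ sections over the fibre $\Sigma_x$, with normalized measure. Let $\Pi_\nu(x)$ be the orthogonal projection onto the sections which are constant in the $\nu$th gauge. In any one of the gauges, the integral kernel of $\sum\zeta_\nu\Pi_\nu$ is $1+O(\sigma^2)$ in the rescaled $C^1$ norm. So its spectral subspaces for the eigenvalues near $1$ form a bundle $E'$ of rank $r$. It has local unitary frames which are within $O(\sigma^2)$ of the constant sections in the same norm.

The unitary part of the evaluation map gives the required identification. In the local frames of $E'$ we still have $|A|\lesssim\sigma$. Fix a metric connection on $N$, and let $B'$ be the average over $\Sigma_x$ of the horizontal part of $A$. Then $|B'|\lesssim\sigma$ in these frames. Horizontal flows preserve the fibre measure, so $dB'$ is the average of the horizontal part of $dA=F-A\wedge A$, up to $O(\sigma^2)$. It is thus bounded.
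\end{proof}

We can now split $A$ into an inner and an outer connection,
\[
\hat A=\pi^*B'+\chi(A-\pi^*B'),\qquad\check A=\pi^*B'+(1-\chi)(A-\pi^*B').
\]
The first is defined on all of $N$. It equals $A$ for $\rho\le\sigma$ and $\pi^*B'$ for $\rho\geq2\sigma$. The second equals $\pi^*B'$ for $\rho\le\sigma$ and $A$ for $\rho\geq2\sigma$. Both have bounded curvature on $\Sigma$. By Lemma \ref{lem:neck}, $\check A$ has bounded curvature on the whole tube.

\subsection{The $L^2$ distance between framed connections}
Consider smooth connections on $\R^4$ with $|F|=O(|y|^{-4})$. A \emph{framing} is a trivialization near infinity which is parallel along rays, and in which $|A|=O(|y|^{-3})$. Extend it by parallel transport to $\R^4\setminus\{0\}$. Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\|A\|_{L^2}\lesssim\bigl\||y|F\bigr\|_{L^2}.
\end{equation}
Let $\mathcal G$ be the group of maps $g:\R^4\to\mathrm U(r)$ with $dg\in L^2$ and $g-1\in L^4$. For framed connections put
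\[
d(A,A')=\inf_{g\in\mathcal G}\|A^g-A'\|_{L^2}.
\]
Equivalently, $d$ is the infimum of $\|\nabla\iota\|_{L^2}$ over unitary bundle maps $\iota$ compatible with the framings.

Attach to a framed connection the measure $m=-\langle F\wedge F\rangle=(|F|^2-2|F^+|^2)\,dy$, and to an ideal instanton its energy measure. For two objects of either kind define
\[
D=d(A,A')+\sup\Bigl\{\int\varphi\,d(m-m'):\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1\Bigr\}.
\]
Given $C_0$, let $\mathcal K\subset\Mb$ be the compact set of elements whose points lie in $\overline{B_1}$ and for which $|F|\le C_0|y|^{-4}$ on $\{|y|>1\}$.

\begin{lemma}\label{lem:dist}
\begin{enumerate}[(i)]
\item Let $A_n$ be framed connections of bounded energy with $|F_{A_n}|\le C_0|y|^{-4}$ for $|y|>1$. Suppose they converge up to gauge, smoothly away from a finite set, to an instanton $A$. Then, for a subsequence and some framing of $A$, $d(A_n,A)\to0$.
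\item Let $A_0\in\M_l$ and $b\in H_{A_0}$. If $A$ and $A^g$ are both within $\delta$ of $A_0$ in $L^2$, with $g\in\mathcal G$, then
\[
|\ip{A^g-A}b|\le C_b\delta^2,\qquad\|gbg^{-1}-b\|_{L^2}\le C_b\delta .
\]
\item $D$ is a metric on $\mathcal K$ inducing its topology. There is a constant $C$ such that $\limsup d_0(q,q_0)/D(q,q_0)\le C$ whenever $q\to q_0$ within one stratum.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Remove from $\overline{B_{2R}}$ the balls of radius $\eta$ around the exceptional points. On the remaining set there are unitary bundle maps $\iota_n$ with $\|\nabla\iota_n\|_\infty\to0$. Extend them into the small balls by radial parallel transport. By Hardy's inequality this costs $O(\eta)+o(1)$ in $L^2$.

On $B_{2R}\setminus B_R$, in the framings, $|d\iota_n|\lesssim R^{-3}$ for large $n$. So $\iota_n$ is within $O(R^{-2})$ of a constant, and can be cut off to that constant at a cost $O(R^{-1})$. Let $\eta\to0$ and $R\to\infty$ slowly. A subsequence of the constants converges, and its limit determines the framing of $A$.

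(ii) We have $\nabla_{A_0}g=g(A^g-A_0)-(A-A_0)g$. So $\|\nabla_{A_0}g\|_{L^2}\lesssim\delta$, and the Kato and Sobolev inequalities give $\|g-1\|_{L^4}\lesssim\delta$. As $b\in L^4$, this proves the second estimate. For the first, write
\[
A^g-A=g^{-1}\bigl(\nabla_{A_0}g+[A-A_0,g-1]\bigr).
\]
We have $\ip{\nabla_{A_0}g}b=0$ because $d_{A_0}^*b=0$. The other terms are $O(\delta^2\|b\|_{L^4})$ by H\"older's inequality.

(iii) Suppose $d(A,A')=0$ for two instantons. A minimizing sequence in $\mathcal G$ converges weakly to a parallel isomorphism respecting the framings. The measures then determine the points, so $D$ is a metric. It is continuous on $\mathcal K$ by the proof of (i), and $\mathcal K$ is compact. This proves the first assertion.

Let $q=(A,y_\nu)$ tend to $q_0=(A_0,y^0_\nu)$ in a stratum. In a suitable gauge $A=A_0+\tau b+o(\tau)$ in $L^2$, where $b\in H_{A_0}$ is a unit vector and $\tau$ is the distance in $\M_l$. By (ii), $\tau\le d(A,A_0)+o(\tau)$. Next test the measures with the components of $y-y_\nu^0$, cut off at a small radius $\eta$. This gives $|y_\nu-y_\nu^0|\le CD(q,q_0)+C(A_0)\eta\tau$. Choose $\eta$ small and use Proposition \ref{prop:adhm}.
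\end{proof}

\section{Regularity of Fueter sections}\label{sec:reg}
In this section $J$ denotes any of $\pm I_2,\pm I_3,\pm I_4$, acting on $W$.

\subsection{Invariant functions near an orbit}
On a vector space one can subtract a constant from a solution of the Dirac equation. On $\Mb$ we subtract the differential of an invariant function instead.

\begin{lemma}\label{lem:whitney}
For every $q\in\mu^{-1}(0)$ there is a $\Gamma$-invariant function $G_q$ on $W$ such that $G_q=0$ and $\nabla G_q(\Psi)=J\Psi$ on the orbit $\Gamma q$. Its gradient is Lipschitz, with a constant independent of $q$. In particular $|\nabla G_q(\Psi)-J\Psi|\lesssim\dist(\Psi,\Gamma q)$.
\end{lemma}

\begin{proof}
By Whitney's $C^{1,1}$ extension theorem and averaging over $\Gamma$, it suffices to prove
\[
|\ip{Jq}{gq}|\lesssim|gq-q|^2\qquad(g\in\Gamma).
\]
Put $g$ in a maximal torus, and decompose $q=\sum q_\lambda$ into weight vectors with respect to $J$. Let $g$ rotate $q_\lambda$ by the angle $\phi_\lambda\in[-\pi,\pi]$. Then
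\[
\ip{Jq}{gq}=\sum|q_\lambda|^2\sin\phi_\lambda,\qquad|gq-q|^2\gtrsim\sum|q_\lambda|^2\phi_\lambda^2,\qquad\sum|q_\lambda|^2\lambda=0 ,
\]
the last identity being the moment map equation.

Let $\Lambda$ be the set of weights with $|\phi_\lambda|<c$. The linear relations among these weights are generated by integer relations from a fixed finite list. The angles satisfy these relations modulo $2\pi$, hence exactly if $c$ is small. So there is a bounded element $\theta$ of the Lie algebra of the torus with $\lambda(\theta)=\phi_\lambda$ for all $\lambda\in\Lambda$. Therefore
\[
\Bigl|\sum_{\lambda\in\Lambda}|q_\lambda|^2\phi_\lambda\Bigr|=\Bigl|\sum_{\lambda\notin\Lambda}|q_\lambda|^2\lambda(\theta)\Bigr|\lesssim\sum_{\lambda\notin\Lambda}|q_\lambda|^2\lesssim|gq-q|^2 .
\]
Since $\sin\phi=\phi+O(\phi^2)$, the inequality follows.
\end{proof}

Call an orbit $\Gamma q\subset W$ \emph{$R$-flat} if $|gq-q|\geq R\dist(g,\Gamma_q)$ for all $g\in\Gamma$, where $\Gamma_q$ is the stabilizer. Every orbit is $R$-flat for some $R>0$.

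\begin{lemma}\label{lem:flat}
\begin{enumerate}[(i)]
\item Let $\Gamma q$ be $R$-flat. The nearest point projection $p$ onto it is smooth within distance $cR$. Put $\tilde G_q(\Psi)=\ip{Jp(\Psi)}\Psi$. If $\Psi\in\mu^{-1}(0)$ has distance $\delta\le cR$ from the orbit and $v$ is horizontal at $\Psi$, then
\[
|d\tilde G_q(v)-\ip{Jp(\Psi)}v|\lesssim R^{-1}\delta^2|v| .
\]
\item Every sequence $\Psi_n\in W$ has a subsequence for which there are $q_n\in W$, with $|q_n-\Psi_n|$ bounded, such that $\Gamma q_n$ is $R_n$-flat and $R_n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $g=e^\xi g_0$ with $g_0\in\Gamma_q$ and $|\xi|=\dist(g,\Gamma_q)$. The component of $gq-q$ normal to the orbit at $q$ is $O(|\xi||gq-q|)=O(|gq-q|^2/R)$. So the orbit has reach at least $cR$, by \cite[Theorem 4.18]{Fe}.

Assume $p(\Psi)=q$. Write $dp(v)=\xi q$ with $\xi$ orthogonal to the stabilizer, so that $|\xi|\le|\xi q|/R$. Differentiate the identity $\ip{\Psi-p(\Psi)}{\xi p(\Psi)}=0$ in the direction $v$, and use $v\perp\xi\Psi$. This gives
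\[
|\xi q|^2=\ip v{\xi(q-\Psi)}+\ip{\Psi-q}{\xi^2q}.
\]
Hence $|\xi\Psi|\lesssim|\xi q|\lesssim\delta|v|/R$. The operator $J\xi$ is symmetric and $\ip{J\xi\Psi}\Psi=0$. So
\[
d\tilde G_q(v)-\ip{Jq}v=\ip{J\xi q}\Psi=\ip{q-\Psi}{J\xi\Psi},
\]
which proves (i).

(ii) We prove the following for all closed subgroups $H\subset\Gamma$, by induction on the dimension and the number of components. After passing to a subsequence and moving $\Psi_n$ by elements of $H$, there is a closed subgroup $H_0\subset H$ such that the $H_0$-averages $q_n$ of $\Psi_n$ stay at bounded distance from $\Psi_n$, and
\[
|gq_n-q_n|\geq R_n\dist(g,H_0)\quad(g\in H),\qquad R_n\to\infty .
\]
We may discard the $H$-fixed component of $\Psi_n$. If what remains is bounded, take $H_0=H$.

Otherwise we may assume $|\Psi_n|\to\infty$ and $\Psi_n/|\Psi_n|\to a$. The stabilizer $H_1$ of $a$ is a proper subgroup of $H$. Move $\Psi_n$ into the normal space $W_a$ of the orbit $Ha$ at $a$, and apply the induction hypothesis to $H_1$. The resulting $q_n$ lie in $W_a$, and $q_n/|\Psi_n|\to a$. Let $g=e^\xi g_1$, with $g_1\in H_1$ and $\xi\perp\operatorname{Lie}H_1$ small. The slice theorem gives
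\[
|gq_n-q_n|\gtrsim|\Psi_n||\xi|+|g_1q_n-q_n| .
\]
For $g$ away from $H_1$ we have $|gq_n-q_n|\gtrsim|\Psi_n|$. This completes the induction.
\end{proof}

\subsection{Integration by parts}
\begin{lemma}\label{lem:parts}
Every bounded $W^{1,2}$ map into $\Mb$ satisfies, in the sense of distributions,
\begin{equation}\label{eq:curl}
\partial_j\ip{J\Psi}{\Psi_i}-\partial_i\ip{J\Psi}{\Psi_j}=2\ip{J\Psi_j}{\Psi_i}.
\end{equation}
\end{lemma}

\begin{proof}
The left side does not change if we subtract $\partial_iG(u)$ from each $\ip{J\Psi}{\Psi_i}$, for an invariant function $G$. Mollify it at scale $\tau$ around a point $x$. Take $G=G_q$, with $q$ given by the Poincar\'e inequality on $B_\tau(x)$. By Lemma \ref{lem:whitney} the mollification is bounded by
\[
\frac C\tau\fint_{B_\tau(x)}d_0(u,[q])|\nabla u|\lesssim\fint_{B_\tau(x)}|\nabla u|^2 .
\]
So the mollifications are equi-integrable, and it is enough to find their limit at almost every $x$.

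Let $x$ be a Lebesgue point of $|\nabla u|^2$ at which $u$ is approximately differentiable, with approximately continuous derivative. Put $q=\Psi(x)$, and take for $G$ the function $\tilde G_q$ times an invariant cutoff function. Near the orbit choose the representatives with $p(\Psi)=q$. By Lemma \ref{lem:flat}(i),
\[
\ip{J\Psi}{\Psi_i}-\partial_iG(u)=\ip{J(\Psi-q)}{\Psi_i}+O(|\Psi-q|^2|\nabla u|).
\]
The left side is everywhere $O(d_0(u,[q])|\nabla u|)$. At the point $x+\tau z$, we have $(\Psi-q)/\tau\to\sum z^j\Psi_j(x)$ and $\Psi_i\to\Psi_i(x)$ in measure. The Sobolev inequality bounds $d_0(u,[q])/\tau$ in $L^4(dz)$, so we may pass to the limit. The limit is the value of the left side of \eqref{eq:curl} for a linear map, which is the right side.
\end{proof}

Write $\D u=\sum I_i\Psi_i$. For $i\neq j$ put $J_{ji}=I_j^*I_i=-J_{ij}$, and define
\[
V_j=-\sum_{i\neq j}\ip{J_{ji}\Psi}{\Psi_i}.
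\]
The Lagrangian $|\nabla u|^2-|\D u|^2$ is a linear combination of the right sides of \eqref{eq:curl}, and
\begin{equation}\label{eq:div}
\operatorname{div}V=|\D u|^2-|\nabla u|^2 .
\end{equation}
The $2$-forms on the right of \eqref{eq:curl} are closed. So the energy-momentum tensor of this Lagrangian is divergence-free, and for compactly supported vector fields $Z$,
\begin{equation}\label{eq:inner}
\Bigl|\int|\nabla u|^2\operatorname{div}Z-2\sum_{i,j}\ip{\Psi_i}{\Psi_j}\partial_iZ^j\Bigr|\lesssim\int|\nabla Z||\nabla u||\D u| .
\end{equation}

\subsection{H\"older continuity}
\begin{proposition}\label{prop:holder}
Every Fueter section is H\"older continuous. On a dense open set it is locally a smooth section of one stratum.
\end{proposition}

\begin{proof}
Put $\mathcal E(s)=s^{-2}\int_{B_s}|\nabla u|^2$. We claim that there are $\tau,\epsilon>0$ such that, for all bounded $W^{1,2}$ maps $u:B_1\to\Mb$,
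\begin{equation}\label{eq:decay}
\int_{B_1}|\D u|^2\le\epsilon\,\mathcal E(1)\quad\Longrightarrow\quad\mathcal E(\tau)\le\tfrac12\mathcal E(1).
\end{equation}

\noindent\textbf{Step 1: A sequence with no radial energy.} Since $\Mb$ is a cone, we may assume $\mathcal E(1)=1$. Insert $Z=(\max(|x|,a)^{-2}-b^{-2})_+\,x$ in \eqref{eq:inner}. For $a<b\le1$ this gives
\[
\mathcal E(b)-\mathcal E(a)=2\int_{B_b\setminus B_a}|x|^{-2}|\Psi_{\rm rad}|^2+O(a^{-2}\sqrt\epsilon),
\]
where $\Psi_{\rm rad}$ is the radial derivative. Suppose \eqref{eq:decay} fails for $\tau=2^{-n}$ and $\epsilon=2^{-10n}$, for every $n$. Select a dyadic annulus on which the integral is $O(1/n)$, and rescale. We obtain maps $u_n$ on $B_2$ of bounded energy with
\begin{equation}\label{eq:contra}
\int_{B_1}|\nabla u_n|^2\geq\frac14,\qquad\int_{B_2}|\D u_n|^2+\int_{B_2\setminus B_1}|\Psi_{\rm rad}|^2\to0 .
\end{equation}

\noindent\textbf{Step 2: The contradiction.} By the Sobolev--Poincar\'e inequality there are $\bar q_n\in\mu^{-1}(0)$ such that $d_0(u_n,[\bar q_n])$ is bounded in $L^4(B_2)$. Apply Lemma \ref{lem:flat}(ii) to $\bar q_n$, and let $\delta$ denote the distance from $\Gamma q_n$. Taylor expansion of $G_{\bar q_n}$ at its orbit shows that, for $\delta\le cR_n$,
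\[
|\tilde G_{q_n}-G_{\bar q_n}-c_n|\lesssim1+\delta^2,\qquad c_n=\ip{J(q_n-\bar q_n)}{\bar q_n}.
\]
Fix a large $K$. With a cutoff function of $\delta/K$, form an invariant function $G$ equal to $\tilde G_{q_n}-c_n$ for $\delta\le K$ and to $G_{\bar q_n}$ for $\delta\geq2K$. For large $n$ and horizontal $v$,
\[
|\ip{J\Psi}v-dG(v)|\lesssim(1+\delta)|v| ,
\]
with a constant independent of $K$. Do this for each $J_{ji}$, with $G_{ji}=-G_{ij}$. The field $V'_j=V_j+\sum_{i\ne j}\partial_iG_{ji}(u_n)$ has the same divergence as $V$.

On $\{\delta>K\}$ we have $\int|V'|\lesssim K^{-1}\|\delta\|_{L^4}^2\|\nabla u_n\|_{L^2}\lesssim K^{-1}$. On $\{\delta\le K\}$, Lemma \ref{lem:flat}(i) gives
\[
V'_j=\ip{\Psi-p(\Psi)}{I_j^*\D u_n-\Psi_j}+O(K^2R_n^{-1}|\nabla u_n|).
\]
By \eqref{eq:contra}, the radial component of this expression tends to zero in $L^2(B_2\setminus B_1)$. Test \eqref{eq:div} with a radial cutoff function equal to $1$ on $B_1$. We find $\limsup\int_{B_1}|\nabla u_n|^2\lesssim K^{-1}$. For large $K$ this contradicts \eqref{eq:contra}, so \eqref{eq:decay} holds.

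\smallskip\noindent\textbf{Step 3: Conclusion.} Write a Fueter section in a trivialization, using coordinates with $e_i=\partial_i$ at the origin. Then $|\D u|\lesssim1+|x||\nabla u|$. For small $s$, either \eqref{eq:decay} applies on $B_s$, or $\mathcal E(s)\lesssim s^2$. Hence $\mathcal E(\tau s)\le\frac12\mathcal E(s)+Cs^2$. Iteration and Morrey's lemma, applied to the functions $d_0(u,q)$, give H\"older continuity.

The preimages of the finitely many strata are therefore locally closed, and the union of their interiors is dense. On this union, $u$ is a continuous $W^{1,2}$ solution of a smooth quasilinear elliptic system of first order. It is smooth by the $L^p$ and Schauder estimates.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:main}}
We pass to subsequences without comment.

\medskip\noindent\textbf{Step 1: Choice of the scale.} We have $h_j(0)\to0$, because $A_j\to B$ away from $P$. On the other hand $\inf_{\mathfrak B}h_j>0$ for large $j$. Otherwise Lemma \ref{lem:neck} would bound $|F_{A_j}|$ uniformly, which is impossible as $k\geq1$. Choose $\xi_j$ with
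\begin{equation}\label{eq:min}
h=h_j:=h_j(\xi_j)\le2\inf_{\xi\in\mathfrak B}h_j(\xi),
\end{equation}
and put $\Theta_j=\Theta_{j,\xi_j}$. Energy concentrates on all of $P$. By Lemma \ref{lem:neck} it can concentrate only on the limit of the graphs of $v_j(\xi_j)$. Hence $\xi_j\to0$.

Apply Lemma \ref{lem:cut}. The outer connections $\check A_j$ have uniformly bounded curvature. By Uhlenbeck's theorem \cite{Uh} they converge up to gauge, weakly in $W^{1,p}$ with $p>8$, and so uniformly. Away from $P$ the limit is gauge equivalent to $B$. The equivalence has bounded derivative, so it extends across $P$. We may therefore identify $E'_j$ with $E|_P$ in such a way that
\begin{equation}\label{eq:bg}
B_j'\to B|_P\quad\text{uniformly}.
\end{equation}

\noindent\textbf{Step 2: The family of slices.} Pull $\hat A_j$ back by $(x,y)\mapsto(x,hy)$. Its restriction to $N_x$ is a connection $u_j(x)$ which is flat near infinity and framed by $E_x$. In Steps 2--5, $F$ denotes the curvature of this slice, and $a_i$ denotes the restriction to the slice of the full curvature contracted with $e_i$. The symbol $\|\cdot\|$ is the $L^2$ norm on a rescaled slice. Lemmas \ref{lem:neck} and \ref{lem:tilt}(i), with \eqref{eq:plus}, give
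\begin{equation}\label{eq:slices}
\int_P\|a\|^2\lesssim1,\qquad\int_P\|F^+\|^2\lesssim h^2,\qquad|F|\le C_0|y|^{-4}\quad(|y|\geq1).
\end{equation}
These bounds include the cutoff region, since $\Sigma$ has volume $O(h^2)$ and $\hat A_j$ has bounded curvature there.

The charge of $u_j(x)$ is an integer independent of $x$. By Lemma \ref{lem:neck}, the energy of $A_j$ in $\{\sigma\le\rho\le\rho_1\}$ is $O(\rho_1^4)$. So its energy in $\{\rho\le\sigma\}$ tends to $8\pi^2k\operatorname{vol}(P)$, and the charge is $k$ for large $j$. In particular
\begin{equation}\label{eq:charge}
\|F\|^2=8\pi^2k+2\|F^+\|^2,\qquad\|(1+|y|)F\|\lesssim1+\|F^+\| .
\end{equation}

Next we derive the approximate equation. Before rescaling, replace each horizontal plane of $\nabla^N$ by the nearest $\Phi_j$-Cayley plane. This plane is spanned by vectors
\[
e_i+(S_{j,i}\,y+h\,s_{j,i})\cdot\partial_y+O((\rho+h)^2).
\]
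The $S_{j,i}$ converge to the coefficients $S_i$ of the horizontal planes of $\nabla^N$. Since $|o_j(\xi_j)|\le h$, the $s_{j,i}$ converge to smooth $s_i$. By Section \ref{sec:cayley}, $s$ is orthogonal to $\ker\gamma$ and
\begin{equation}\label{eq:s}
\gamma(s)=-\lim h^{-1}o_j(\xi_j)\in\mathcal O .
\end{equation}
Equation \eqref{eq:mixed} holds exactly in a frame adapted to this Cayley plane. Passing to the frame $(e_i+(S_{j,i}y+hs_{j,i})\cdot\partial_y,\ \partial_{y^a})$ causes an error $O((\rho+h)(t+w))$. Its $L^2$ norm on $\{\rho\le\sigma\}$ is $O(\sigma h)$. After rescaling we obtain
\begin{equation}\label{eq:approx}
\sum_iI_i\bigl(a_i+i_{S_iy+s_i}F\bigr)=\mathcal E_j'+\mathcal E_j'' .
\end{equation}
Here $\int_P\|\mathcal E_j'\|^2\to0$. The term $\mathcal E_j''$ is supported in $\{|y|\geq h^{-1/2}\}$ and satisfies $\int_P\|\mathcal E_j''\|^2\lesssim1$.

\medskip\noindent\textbf{Step 3: Convergence of the slices.} We begin with an observation about a sequence of points $x_j\in P$ such that
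\begin{equation}\label{eq:good}
h^2\fint_{B_{Rh}(x_j)}\|a\|^2+\fint_{B_{Rh}(x_j)}\int_{\{\rho\le\sigma\}}t^2\,dy\to0\qquad\text{for every }R .
\end{equation}
Dilate $A_j$ by $h^{-1}$ in all eight directions around $(x_j,0)$. The contraction of the curvature with each $e_i$ tends to zero in $L^2_{\rm loc}$. By \eqref{eq:stat}, the limit of the energy measures is then invariant under translations in $x$. So it has the form $dx\otimes m'$. By \eqref{eq:plus}, \eqref{eq:slices} and \eqref{eq:charge}, $m'$ has mass $8\pi^2k$. By Proposition \ref{prop:std}(ii), $m'$ has finitely many atoms, and away from them the connections converge smoothly up to gauge. We conclude:
\begin{itemize}
\item[$(*)$] Away from the atoms of $m'$, a subsequence of $u_j(x_j)$ converges smoothly, up to gauge, to an ASD connection whose energy density is the non-atomic part of $m'$.
\end{itemize}
The limit extends over the atoms, by Uhlenbeck's removable singularity theorem. Suppose also that $\|F^+(x_j)\|\to0$. The energy which the slices lose at an atom is then a loss of Chern--Weil charge, so it lies in $8\pi^2\mathbb Z_{\geq0}$. By Lemma \ref{lem:dist}(i), a subsequence of $u_j(x_j)$ converges in $D$ to an element of $\mathcal K$.

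The quantities in \eqref{eq:good}, and $\|F^+\|^2$, have integral $O(h^2)$ over $P$. Hence $D(u_j(x),\mathcal K)\to0$ for almost every $x$.

We now work in a local trivialization. Put $f_j=1+\|a\|+\|F^+\|$, which is bounded in $L^2$. Along a curve in the base, use a gauge which is parallel in the direction of the curve. In this gauge the derivative of the slice connection is the corresponding component of $a$, while the framing moves by parallel transport for $B'_j$. By \eqref{eq:hardy}, \eqref{eq:bg} and \eqref{eq:charge}, the $d$-speed of $u_j$ is $O(f_j)$. The measures $m_j$ of the slices satisfy $\partial_{e_i}m_j=-2d\langle a_i\wedge F\rangle$, and so
\begin{equation}\label{eq:transport}
\partial_{e_i}\int\varphi\,dm_j=-2\int\ip{i_{\nabla\varphi}F}{a_i}+O\bigl(\operatorname{Lip}\varphi\,\|F^+\|\|a\|\bigr).
\end{equation}
Thus the $D$-speed of $u_j$ is $O(f_j+f_j\|F^+\|)$. The second term tends to zero in $L^1$.

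Apply Rellich's theorem to the functions $D(u_j,q)$, for $q$ in a countable dense subset of $\mathcal K$. Since $D(u_j,\mathcal K)\to0$ almost everywhere, we obtain a map $u$ into $\mathcal K$ with $D(u_j,u)\to0$ almost everywhere. It satisfies
\[
|\nabla D(u,q)|\le Cf\qquad(q\in\mathcal K),
\]
where $f\in L^2$ is the weak limit of $f_j$. The framed slices are globally defined, so $u$ is a section of $\mathfrak M_k$. This proves (ii).

\medskip\noindent\textbf{Step 4: The limit is of class $W^{1,2}$.} We must pass from $D$ to $d_0$. On almost every coordinate segment $[x,x']$, $u$ is absolutely continuous for $D$, with speed at most $Cf$. Reparametrize the segment by $\int f$, and consider $\phi=d_0(u(x),u(\cdot))$.

By Lemma \ref{lem:dist}(iii), $\phi$ is continuous. Moreover, its restriction to the preimage $\Omega_S$ of a stratum $S$ has pointwise Lipschitz constant at most $C$. Hence $|\phi(\Omega_S)|\le C|\Omega_S|$. The image of $\phi$ is an interval, so summing over the strata gives
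\[
d_0(u(x),u(x'))\le C\int_x^{x'}f .
\]

\noindent\textbf{Step 5: The limit equation.} Let $\nabla^s$ be defined like $\nabla$, but using the affine connection on $N$ with horizontal vectors $e_i+(S_iy+s_i)\cdot\partial_y$. We prove that $\gamma(\nabla^su)=0$ almost everywhere.

Fix a point $x_0$ of approximate differentiability of $u$ at which the weak limit of the measures $f_j^2\,dx$ has finite upper density. Almost every point has these properties. Write $u(x_0)=(A_0,\sum m_\nu y_\nu)$. Take coordinates with $x_0=0$ in which the limit frame satisfies $e_i(0)=\partial_i$. Change the trivializations of $N$ and $E|_P$, by similarities and unitary maps depending smoothly on $x$, so that $S$, $s$ and $B$ vanish at $0$. At that point $\nabla^s_iu=\partial_iu$. For $|x|\lesssim\tau$, \eqref{eq:approx} now gives
\begin{equation}\label{eq:frozen}
\sum_iI_ia_i=\mathcal E_j'+\mathcal E_j''+O(\tau f_j)\quad\text{in }L^2(\R^4),
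\end{equation}
where $a_i$ refers to $\partial_i$. We average against the probability density
\[
\kappa_\tau(x)=\prod_{i}\tau^{-2}(\tau-|x^i|)_+ ,
\]
and let first $j\to\infty$ and then $\tau\to0$.

\smallskip\emph{The connection.} Let $\dot A_i\in H_{A_0}$ be the connection component of $\partial_iu(0)$. Let $b\in H_{A_0}$ and put $b_i=I_i^*b$. Choose representatives $A_j(x)$ of $u_j(x)$, measurably in $x$, with
\[
\|A_j(x)-A_0\|\le d(u_j(x),A_0)+1/j .
\]
On the segment from $x$ to $x+\tau\partial_i$, compare them with the parallel gauge starting from $A_j(x)$. By \eqref{eq:bg}, the framing changes by $O(\tau^2)$ along the segment when $j$ is large. All the connections involved are thus within $O(\delta)$ of $A_0$, where
\[
\delta=d(u_j(x),A_0)+\int_0^\tau f_j(x+\lambda\partial_i)\,d\lambda .
\]
In the parallel gauge the derivative of the connection is $a_i$. Both estimates of Lemma \ref{lem:dist}(ii) now give
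\begin{equation}\label{eq:increment}
\ip{A_j(x+\tau\partial_i)-A_j(x)}{b_i}=\int_0^\tau\ip{a_i}{b_i}(x+\lambda\partial_i)\,d\lambda+O(\delta^2).
\end{equation}
The functions $d(u_j,A_0)$ are bounded in $W^{1,2}$, so they converge in $L^2$. By the choice of $x_0$ and the Poincar\'e inequality, the mean of $\delta^2$ over $\{|x|\lesssim\tau\}$ is $O(\tau^2)$ in the limit $j\to\infty$.

By approximate differentiability and Lemma \ref{lem:dist}(ii), in the same limit
\[
\ip{A_j(x)-A_0}{b_i}=\textstyle\sum_nx^n\ip{\dot A_n}{b_i}+o(\tau)
\]
outside a set of relative measure $o(1)$. The mean square bound makes this exceptional set negligible.

For each $i$, $\kappa_\tau$ is the convolution of the uniform measure on $[0,\tau\partial_i]$ with a probability density of size $O(\tau^{-4})$. Average \eqref{eq:increment} against the latter, divide by $\tau$, and sum over $i$. We obtain
\[
\Bigl\langle\sum_iI_i\dot A_i,b\Bigr\rangle=\int\kappa_\tau\Bigl\langle\sum_iI_ia_i,b\Bigr\rangle\,dx+o(1).
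\]
The right side tends to zero by \eqref{eq:frozen}. Here the term $\mathcal E''_j$ disappears because $b\in L^2$ and the support of $\mathcal E_j''$ moves to infinity. Thus $\sum I_i\dot A_i=0$.

\smallskip\emph{The points.} Fix $\nu$ and a unit vector $v\in\R^4$. Let $\zeta$ cut off between the radii $\eta$ and $2\eta$ around $y_\nu$, where $\eta$ is small, and let $\Omega_\eta$ be the closed annulus between these radii. Put $\varphi_i=\zeta\,\ip{I_i^*v}{y-y_\nu}$. By \eqref{eq:transport} and \eqref{eq:commute},
\[
\sum_i\partial_i\int\varphi_i\,dm_j=-2\int\zeta\Bigl\langle i_vF,\sum_iI_ia_i\Bigr\rangle+O\bigl(f_j(\|F^+\|+\|F\|_{L^2(\Omega_\eta)})\bigr).
\]
Average against $\kappa_\tau$ and take the limits. On the right, \eqref{eq:frozen} and the approximate continuity of $u$ leave only $O(\|F_{A_0}\|_{L^2(\Omega_\eta)})$. The left side tends to
\[
8\pi^2m_\nu\Bigl\langle v,\sum_iI_i\partial_iy_\nu\Bigr\rangle+O(\eta),
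\]
where the error comes from the variation of the smooth energy density. Letting $\eta\to0$ gives $\sum I_i\partial_iy_\nu=0$. Hence $\gamma(\nabla^su)=0$ at $x_0$.

\medskip\noindent\textbf{Step 6: The obstruction vanishes.} The centre of mass $c=c(u)$ is a $W^{1,2}$ section of $N$. By Step 5 it satisfies $Lc=\gamma(s)$. By \eqref{eq:s} the right side is orthogonal to the image of $L$. So both sides vanish, and
\begin{equation}\label{eq:obstruction}
s=0,\qquad c\in\ker L,\qquad o_j(\xi_j)=o(h).
\end{equation}
Thus $u$ is a Fueter section, and (iii) follows from Proposition \ref{prop:holder}.

\medskip\noindent\textbf{Step 7: Nontriviality.} Suppose that (i) fails. Then the energy measure of $u(x)$ is $8\pi^2k\,\delta_{c(x)}$ for every $x$. Put $\xi_j'=\xi_j+hc$, and let $\rho'$ be the radial function of $\Theta_{j,\xi'_j}$. Since $\xi_j\to0$, Section \ref{sec:height} and \eqref{eq:obstruction} give
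\[
o_j(\xi'_j)=o(h),\qquad\rho'=|y-hc(x)|+o(h)\quad\text{on }\{\rho\lesssim\sigma\},
\]
in the unrescaled coordinates. By Lemma \ref{lem:neck} and the convergence of $A_j$ away from $P$, we have $h_j(\xi_j')\le Kh$ for a fixed $K$. So Lemma \ref{lem:tilt} applies to $\xi_j'$ with $Kh$ in place of $h$.

Use the convergence of the energy measures from Step 3, together with \eqref{eq:charge} and Lemma \ref{lem:tilt}(i). The tails are controlled by Lemma \ref{lem:neck}. We obtain
\[
h^{-2}\int_{\{\rho'\le2\sqrt{Kh}\}}\rho'^2|F_{A_j}|^2\longrightarrow8\pi^2k\int_P\int_{N_x}|y-c(x)|^2\,d\delta_{c(x)}(y)=0 .
\]
Apply Lemma \ref{lem:tilt}(ii) with $\ell\to0$ slowly. It gives
\[
s^{-4}\int_{B_s(z)}\rho'^2|F_{A_j}|^2=o(h^2),
\]
uniformly over all balls contained in $\{\rho'\le2Kh\}$. Fix $\eta>0$. For $\eta h\le\rho'(z)\le Kh$, take $s=\rho'(z)/4$ and use Proposition \ref{prop:std}(ii). It follows that $\rho'^2|F_{A_j}|\to0$ uniformly on this region. Hence $h_j(\xi_j')\le\eta h$ for large $j$. For $\eta<\frac12$ this contradicts \eqref{eq:min}. \qed

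\subsection{Proof of Theorems \ref{thm:spinor} and \ref{thm:vanishing}}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:spinor}}]
Over a coordinate ball $O\subset P$, the ADHM description for $r=2$ and $k=1$ reads
\[
\mathfrak M_1=N\times\bigl(\operatorname{Re}(S^+\otimes E)/\pm1\bigr).
\]
As $\Phi$ is torsion-free, the isomorphism $\Lambda^+N\cong\Lambda^+TP$ is parallel. The Fueter equation on the second factor is then $D_B\psi=0$; see \cite{DS,W1,W2}. Let $u^\circ$ be the second component of the section in Theorem \ref{thm:main}, and let $Z$ be its zero set. By (i) and (iii), $Z$ is closed and $Z\neq P$.

\smallskip\noindent\textbf{Step 1: There is no local monodromy.} Let $\lambda$ be a smooth loop in $O\setminus Z$. By Fubini's theorem and Fatou's lemma, we may translate $\lambda$ slightly and pass to a subsequence so that the following hold.
\begin{itemize}
\item $D(u_j,u)\to0$ almost everywhere on $\lambda$.
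\item $\int_\lambda(\|a\|^2+h^{-2}\|F^+\|^2)$ is bounded.
\item For a sequence $R_j\to\infty$ with $R_j^4h\to0$, the quantity in \eqref{eq:good} with $R=R_j$ has integral $O(h^2)$ over $\lambda$.
\end{itemize}
By the speed bound in Step 3 above, the first two properties give $D(u_j,u)\to0$ uniformly on $\lambda$. The third gives \eqref{eq:good} for every sequence $x_j\in\lambda$, because $B_{Rh}(x_j)\subset B_{R_jh}(x)$ for all $x$ in an arc of length $h$.

Let $x_j\to x$ on $\lambda$. In $(*)$, the limit connection has the same energy density as $u(x)$. Its energy is $8\pi^2$, since $x\notin Z$. So $m'$ has no atoms, and $u_j(x_j)$ converges smoothly on all of $\R^4$.

By \eqref{eq:slices}, the curvatures are also uniformly bounded near infinity when regarded on $S^4$. Hence $u_j\to u$, uniformly on $\lambda$, in the Banach manifold $\mathcal B$ of framed $W^{1,p}$ connections on $S^4$ modulo gauge, with $p>4$. The loop $u_j\circ\lambda$ is contractible in $\mathcal B$, because $u_j$ is defined and continuous on all of $O$. So $u\circ\lambda$ is contractible in $\mathcal B$ too.

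Now $\M_1\simeq\mathrm{SO}(3)$, and $\mathcal B$ is homotopy equivalent to the space $\Omega^3_1S^3$ of based maps $S^3\to S^3$ of degree one \cite{AJ}. A change of framing conjugates the clutching function. The inclusion $\M_1\to\mathcal B$ therefore induces the $J$-homomorphism $\pi_1\mathrm{SO}(3)\to\pi_4S^3$, which is an isomorphism. Thus $u\circ\lambda$ is contractible in $\M_1$.

\smallskip\noindent\textbf{Step 2: Lifting.} By Step 1, $u^\circ$ lifts over $O\setminus Z$ to a section $\psi$ of $\operatorname{Re}(S^+\otimes E)$. Extend $\psi$ by zero. It is continuous and of class $W^{1,2}$, and $D_B\psi=0$ almost everywhere. So it is smooth. By unique continuation and the connectedness of $P$, the set $Z$ has empty interior.

Take a good cover of $P$ by such balls. On an overlap, two lifts agree up to sign at each point. By unique continuation the sign is constant. Of the two transition maps between the local spin structures, choose the one which matches the lifts. These maps satisfy the cocycle condition, since $\psi\neq0$ on a dense set. They define a spin structure with a nonzero global harmonic spinor. In the $G_2$ case the local lifts are independent of the circle variable, and we glue them over $Q$.
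\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:vanishing}}]
Suppose that a sequence bubbles, and let $u=[\Psi]$ be given by Theorem \ref{thm:main}. Locally $\Psi$ takes values in a sum of copies of $N$ and of $S^+\otimes E$. Let $\mathcal R$ be the corresponding sum of copies of $\mathcal R_N$ and $\mathcal R_B$. Write the connection on this sum as $\partial_i+\Gamma_i$, and put $\tilde\nabla_i\Psi=\Psi_i+\Gamma_i\Psi$.

The local form of the Weitzenb\"ock formula expresses
\[
|\gamma(\tilde\nabla\Psi)|^2-|\tilde\nabla\Psi|^2-\ip{\mathcal R\Psi}\Psi
\]
as the divergence of the covariant version of the field $V$ in \eqref{eq:div}. Its proof uses only \eqref{eq:curl} and the chain rule for $\Gamma$-invariant quadratic functions. So it is valid for $u$.

The vector $\tilde\nabla_{e_i}\Psi$ is the sum of the horizontal representative of $\nabla_{e_i}u$ and a vector $\xi_i\Psi$ tangent to the orbit. On $\mu^{-1}(0)$, the four spaces $I_i(\mathfrak u(k)\Psi)$ are orthogonal to each other, to the horizontal space, and to $\mathbb H\Psi$. So the terms $\xi_i\Psi$ cancel from the formula and from $V$. Integrating over $P$ gives
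\[
\int_P|\nabla u|^2+\ip{\mathcal R\Psi}\Psi=\int_P|\gamma(\nabla u)|^2=0 .
\]
Hence $\Psi=0$ everywhere, which contradicts Theorem \ref{thm:main}(i).
\end{proof}

\end{document}
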